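\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylem}[mythm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[mythm]{Definition}
\newtheorem{myrmk}[mythm]{Remark}
\newcommand{\Exact}{\operatorname{Exact}}
\newcommand{\cyl}{\operatorname{cyl}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\numberwithin{equation}{section}
\begin{document}

\title{Fourier Decay for Continued Fractions with Arbitrary Digit Restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a measure whose partial quotients are independent has polynomial Fourier decay if and only if it satisfies a ball condition with some positive exponent. The partial quotients need not be bounded or identically distributed, and a subexponential amount of dependence is allowed. Consequently, if the $n$th partial quotient is restricted to an arbitrary set $\mathcal{A}_n$, the resulting set has positive Fourier dimension exactly when it has positive Hausdorff dimension. We also deduce that every non-Liouville Diophantine type is attained by a normal number.
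\end{abstract}

\section{Introduction}
\subsection{Metrical Diophantine approximation}
The rational approximations to an irrational number $x=[0;a_1,a_2,\ldots]$ are governed by its partial quotients, or \textbf{digits}, since the convergents satisfy $|x-p_n/q_n|\asymp a_{n+1}^{-1}q_n^{-2}$. Many sets in Diophantine approximation are therefore studied through sets of the form
\[E(\mathcal{A}):=\{[0;a_1,a_2,\ldots] : a_n\in\mathcal{A}_n\text{ for all }n\},\]
where $\mathcal{A}=(\mathcal{A}_n)$ is a sequence of nonempty subsets of $\mathbb{N}$. Taking $\mathcal{A}_n=\{1,\ldots,N\}$ gives badly approximable numbers. Good \cite{Good} and \L uczak \cite{Luczak} compute Hausdorff dimensions when the digits are forced to grow.

In other problems the permitted digits depend on the current denominator. An example is the set $\Exact(\psi)$ studied by Bugeaud \cite{Bugeaud}. It consists of those $x$ for which $|x-p/q|\le\psi(q)$ has infinitely many solutions, while $|x-p/q|\le c\psi(q)$ has only finitely many for each $c<1$.

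\subsection{Normal numbers and Fourier dimension}
A probability measure $\mu$ on $\mathbb{R}$ satisfies a \textbf{ball condition} with exponent $\delta$ if $\mu(L)\lesssim|L|^\delta$ for all intervals $L$. It has \textbf{polynomial Fourier decay} if $|\hat\mu(\xi)|\lesssim|\xi|^{-\sigma}$ for some $\sigma>0$. We say that a set has \textbf{positive Fourier dimension} if one of its compact subsets supports a measure with such decay. By the criterion of Davenport, Erd\H{o}s and LeVeque \cite{DEL}, almost every point for such a measure is normal to every base.

Polynomial decay implies a ball condition, so positive Fourier dimension implies positive Hausdorff dimension; see \cite{Mattila}. The middle-thirds Cantor set shows that both converses fail in general. We will show that they hold for measures and sets specified one partial quotient at a time.

\subsection{Fourier decay for continued fractions}
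Kaufman \cite{Kaufman80} proves that $E(\mathcal{A})$ has positive Fourier dimension when all the $\mathcal{A}_n$ equal one finite set and the Hausdorff dimension exceeds $2/3$. Queff\'elec and Ramar\'e \cite{QR} lower this threshold to $1/2$. Jordan and Sahlsten \cite{JS} treat a class of Gibbs measures of dimension greater than $1/2$, and thereby solve Salem's problem on the Minkowski question mark function. Hochman and Shmerkin \cite{HS} obtain normal numbers with no dimension threshold. Bourgain and Dyatlov \cite{BD} bring the sum-product phenomenon into the subject, and Sahlsten and Stevens \cite{SS} use it to obtain Fourier decay with no threshold. Further developments include \cite{ARW,BB,BS,LS}. These results concern measures generated by a fixed dynamical system or iterated function system.

Without stationarity, results have been obtained for particular sets. Kaufman \cite{Kaufman81} treats the well-approximable numbers. Fraser and Wheeler \cite{FW1,FW2} prove that $\Exact(\psi)$ has positive Fourier dimension when $\psi$ is decreasing, $q^2\psi(q)\to0$, and $-\log\psi(q)/\log q$ has a finite limit. They use different arguments for small and large values of the limit. Tan and Zhou \cite{TZ} and Fraser \cite{Fraser} study related constraints. He, Li and Wang \cite{HLW} find the optimal decay exponent for measures giving full mass to $\Exact(\psi)$ when the lower limit of this ratio exceeds $2$; they do not require the closed support to lie in the set.

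The main obstacle to a general theorem comes from large digits. If $a_{n+1}$ is a large power of $q_n$, then over a long range of frequencies $\hat\mu(\xi)$ is essentially an average of $e^{-2\pi i\xi p/q}$ over a set of fractions, with $\xi$ far larger than $q^2$. The argument of \cite{Kaufman81} needs a complete sum over $p$, and the linearization in \cite{BD} needs $\xi$ to be at most about $q^2$. For general digit restrictions neither is available.

\subsection{Results}
We allow some dependence between the digits, so that the choice of a digit can take into account the approximate size of $q_n$.

\begin{mydef}\label{def:memory}
A probability measure on the irrationals of $(0,1)$ has \textbf{small memory} if there are numbers $M_N=e^{o(N)}$ with the following property. For every $N$ there are random variables $\omega_0,\ldots,\omega_N$, called states, each taking at most $M_N$ values, such that for $1\le n\le N$ the conditional law of $(a_n,\omega_n)$ given all earlier digits and states depends only on $\omega_{n-1}$. This conditional law may vary arbitrarily with $n$.
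\end{mydef}

Every measure with independent digits has small memory, with $M_N=1$. So does every Markov measure on a finite set of digits, whether or not it is homogeneous in time.

\begin{mythm}\label{mainthm}
For every $\delta>0$ there is $\sigma>0$ such that the following holds. If $\mu$ has small memory and satisfies a ball condition with exponent $\delta$, then $|\hat\mu(\xi)|\lesssim_\mu|\xi|^{-\sigma}$. In particular, a measure with independent digits has polynomial Fourier decay if and only if it satisfies a ball condition with some positive exponent.
\end{mythm}

This decides the positivity of the Fourier dimension for all of the sets $E(\mathcal{A})$.

\begin{mythm}\label{digitthm}
For any sequence $\mathcal{A}$ of nonempty subsets of $\mathbb{N}$, the set $E(\mathcal{A})$ has positive Fourier dimension if and only if it has positive Hausdorff dimension. In that case it contains normal numbers.
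\end{mythm}

Say that two irrationals have the same \textbf{Diophantine type} if there is a constant $C$ such that each convergent denominator of either number is within a factor $C$ of a convergent denominator of the other. Since $|x-p_n/q_n|\asymp(q_nq_{n+1})^{-1}$, the type records the denominator and the quality of every good approximation, up to bounded factors.

\begin{mythm}\label{typethm}
Let $\alpha$ be irrational. The set of numbers with the same Diophantine type as $\alpha$ has positive Fourier dimension if and only if $\alpha$ is not a Liouville number. In that case it contains normal numbers.
\end{mythm}

For sets of exact order we obtain a single argument for all exponents, in which the limit assumed in \cite{FW1,FW2} need not exist.

\begin{mythm}\label{exactthm}
Let $\psi:\mathbb{N}\to(0,\infty)$ be non-increasing with $q^2\psi(q)\to0$. Then $\Exact(\psi)$ has positive Fourier dimension if and only if $\liminf_{q\to\infty}-\log\psi(q)/\log q<\infty$.
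\end{mythm}

Finally, normality does not require a uniform ball condition.

\begin{mythm}\label{normalthm}
Suppose that the digits are independent under $\mu$, and that $\mu$ vanishes on all Borel sets of Hausdorff dimension zero. Then $\hat\mu(\xi)\to0$ as $|\xi|\to\infty$, and $\mu$-almost every number is normal.
\end{mythm}

\begin{myrmk}
We do not compute $\sigma$, and the proof would give a very small value. Our results decide when the Fourier dimension is positive, but do not determine it. In particular, they do not decide whether the badly approximable numbers form a Salem set.
\end{myrmk}

\section{Notation}\label{sec:notation}
We write $e(t)=e^{2\pi it}$. A \textbf{word} is a finite sequence $G=(a_1,\ldots,a_n)$ of positive integers, and juxtaposition denotes concatenation. Put
\[M(G)=\begin{pmatrix}K(G)&K'(G)\\ p(G)&p'(G)\end{pmatrix}:=\begin{pmatrix}a_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_n&1\\1&0\end{pmatrix}.\]
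The \textbf{continuant} $K(G)$ is the largest entry, and is unchanged when $G$ is reversed. We have
\begin{equation}\label{eq:continuants}
K(G)K(G')\le K(GG')\le2K(G)K(G'),\qquad K(G)\le\prod_{i}(a_i+1)\le2K(G)^2.
\end{equation}
The numbers whose expansions begin with $G$ form an interval $\cyl(G)$, of length between $K(G)^{-2}/2$ and $K(G)^{-2}$. We set
\[l(G):=p(G)/K(G)=[0;a_1,\ldots,a_n],\qquad r(G):=K'(G)/K(G)=[0;a_n,\ldots,a_1].\]
To each word we attach two functions of two variables:
\[\ell_G(x,y):=K(G)+p(G)x+K'(G)y+p'(G)xy,\qquad f_G(x,y):=\ell_G(x,y)^{-2}.\]
If the complex numbers $x,y$ are within $1/10$ of $[0,1]$, then
\begin{equation}\label{eq:ellsize}
0.59\,K(G)\le|\ell_G(x,y)|\le5K(G).
\end{equation}
The map $t\mapsto(p(G)+p'(G)t)/(K(G)+K'(G)t)$ places $G$ in front of the expansion of $t\in[0,1]$. Its derivative is $(-1)^nf_G(0,t)$.

A \textbf{combination} $Z$ is a formal integer linear combination of words with the same number of digits. We extend $G\mapsto f_G$ linearly, and concatenation bilinearly, to combinations.

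In Sections \ref{sec:pieces}--\ref{sec:window} the frequency $\xi$ tends to infinity along a sequence, and implicit constants are independent of $\xi$. A quantity is \textbf{negligible} if it is $O(\xi^{-a})$ for some fixed $a>0$. It is \textbf{large} if its modulus is at least $\xi^{-o(1)}$. We often use the following observation. If a bounded random variable has large mean, and we condition on a second variable, then the conditional mean is large for some value of that variable outside any given event of negligible probability.

\section{Outline}
We prove Theorem \ref{mainthm} by contradiction in Sections \ref{sec:pieces}--\ref{sec:end}, postponing the proofs of four lemmas. Section \ref{sec:pieces} turns a large Fourier coefficient into a large exponential sum over boundedly many independent words. As in \cite{BD}, we keep some of these words random, freeze the words between them, and aim to apply a sum-product estimate.

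That estimate applies only in a narrow range of frequencies, which our frequency far exceeds. The new step is to lower the frequency into this range. H\"older's inequality allows us to replace a random word by a combination in which many moments cancel, in the manner of Vinogradov's method. (Bourgain and Garaev \cite{BG} use high moments for related multilinear sums of reciprocals.) The difficulty is to avoid lowering the frequency too far. For short words an integrality argument suffices. For a single large digit, drawn from an arbitrary sparse set, we use the theorem of Bourgain, Demeter and Guth \cite{BDG}.

Section \ref{sec:osc} states the lemmas, Section \ref{sec:geom} chooses the words to which they are applied, and Section \ref{sec:end} completes the argument. The lemmas are proved in Sections \ref{sec:CF}--\ref{sec:window}. Section \ref{sec:measures} deduces Theorems \ref{digitthm}--\ref{normalthm}. The two deep estimates that we quote are stated in the Appendix.

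\section{Cutting the expansion into independent pieces}\label{sec:pieces}
Suppose that Theorem \ref{mainthm} fails for some $\delta\in(0,1]$. For each $n$ we can then find a counterexample to decay with exponent $1/n$, at a frequency as large as we please. So there is a sequence of measures $\mu$ and frequencies $\xi\to\infty$ along which
\begin{equation}\label{eq:contra}
\hat\mu(\xi)\text{ is large},\qquad \mu(L)\le\xi^{o(1)}|L|^\delta\text{ for all intervals }L,\qquad M_N=\xi^{o(1)},
\end{equation}
where $N:=\lceil3\log\xi\rceil$. Put $c:=\delta^2/100$. Let $h\in(0,c/2]$ be a constant depending only on $\delta$, which will be chosen in Section \ref{sec:geom}.

We will work with independent random words $G_1,\ldots,G_m$, called \textbf{pieces}. Each piece has a nonrandom number of digits, and its continuant lies in a nonrandom interval $[K_i,2K_i)$. The \textbf{size} $s(G_i)$ and the \textbf{entropy} $H(G_i)$ are the constants for which
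\[K_i=\xi^{s(G_i)+o(1)},\qquad\max_G\PP(G_i=G)=\xi^{-H(G_i)+o(1)}.\]
A \textbf{stretch} is a concatenation of consecutive pieces. By independence and \eqref{eq:continuants}, size and entropy extend additively to stretches.

\begin{mylem}\label{lem:pieces}
Along a subsequence there are a fixed number of pieces $G_1,\ldots,G_m$, and an interval $J\subset[0,1]$ with $|J|\ge\xi^{-1/2}$, having the following properties.
\begin{enumerate}
\item[(i)] Every piece is a single digit or has size at most $2h$. A piece preceded by pieces of total size $u$ has size at most $\max(2h,2u/\delta)$.
\item[(ii)] The total size lies in $[c,6c/\delta]$.
\item[(iii)] Every stretch $I$ has $H(I)\le2s(I)$. If $I$ begins with $G_1$, then $H(I)\ge2\delta s(I)$.
\item[(iv)] The mean of $e\bigl(\xi\int_Jf_{G_1\cdots G_m}(0,t)\,dt\bigr)$ is large.
\end{enumerate}
\end{mylem}
\begin{proof}
Truncating the expansion of $x$ after $N$ digits moves $x$ by $O(\xi^{-2})$, so it leaves the mean of $e(\xi x)$ large. Cut the digits into words from left to right, as follows. A digit that is at least $\xi^h$ forms a word by itself. Smaller digits are accumulated until either the continuant reaches $\xi^h$, or the next digit is at least $\xi^h$. In the second case, if the continuant is still below $\xi^h$, call the word incomplete. Accumulated words have continuant at most $2\xi^{2h}$.

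Round each continuant down to a power of two. Stop after the first word, other than an incomplete one, at which the product of the rounded continuants is at least $\xi^c$. This produces $O(1/h)$ words, and those before the last have total continuant at most $\xi^{2c}$. If one of the words is a digit greater than $\xi$, then $x$ is within $1/\xi$ of a fraction with denominator at most $\xi^{2c}$. This event has probability at most $\xi^{4c-\delta+o(1)}$, and we discard it.

Now record, for each word, which rule produced it, its number of digits, its rounded continuant, and the state at its end. There are $\xi^{o(1)}$ possible records. We may therefore condition on one record of large probability, keeping the mean of $e(\xi x)$ large. Given the states at fixed cutting times, the words and the remaining digits are independent. The rest of the record imposes a separate condition on each word, so this independence persists. These words are our pieces.

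At most $4K_i^2$ words with a given number of digits have continuant below $2K_i$. Passing to a subsequence, we may thus assume that $m$ is fixed and that the sizes and entropies exist, with $H\le2s$. The conditioned measure still satisfies the ball condition in \eqref{eq:contra}. Applying it to the cylinder of the most probable value of an initial stretch gives the rest of (iii).

Suppose a single digit of size $s$ is preceded by pieces of total size $u$. Then $x$ is always within $\xi^{-s+o(1)}$ of one of $\xi^{2u+o(1)}$ fractions. The ball condition gives $\delta s\le2u$, which proves (i). The total size is at least $c$ and at most $2c+4c/\delta$, which proves (ii).

Let $y\in[0,1]$ be the continued fraction formed by the remaining digits up to the $N$th. The most probable value of $G_1\cdots G_m$ has probability at least $\xi^{-12c/\delta-o(1)}$. By independence and the ball condition, $y$ lies in any given interval of length $2\xi^{-1/2}$ with probability at most $\xi^{12c/\delta-\delta/2+o(1)}$, which is negligible. If $y'$ is an independent copy of $y$, the Cauchy--Schwarz inequality gives
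\[|\E\,e(\xi x)|^2\le\E_{y,y'}\Bigl|\E_{G_1,\ldots,G_m}\,e\Bigl(\xi\int_{y'}^{y}f_{G_1\cdots G_m}(0,t)\,dt\Bigr)\Bigr|.\]
We obtain (iv) by fixing suitable $y,y'$ with $|y-y'|\ge\xi^{-1/2}$.
\end{proof}

\section{The oscillation argument}\label{sec:osc}
The function $f_G$ is approximately multiplicative under concatenation. We need this to remain true for combinations in which almost everything cancels. The following property guarantees it.

\begin{mydef}
Let $(x,y)\in[0,1]^2$ and $0<\rho,\rho'\le1/10$. A combination $Z$ is \textbf{$(\rho,\rho')$-stable} at $(x,y)$ if $f_Z(x,y)\ne0$ and $|f_Z(x',y')|\lesssim|f_Z(x,y)|$ for all complex $x',y'$ with $|x'-x|\le\rho$ and $|y'-y|\le\rho'$.
\end{mydef}

By \eqref{eq:ellsize}, a single word, including the empty word, is stable at every point and for all radii.

\begin{mylem}[Gluing lemma]\label{lem:glue}
Let $S$ be a word. Suppose that $Z$ is $(\rho_1,\rho_2)$-stable at $(x,l(S))$, that $Z'$ is $(\rho_3,\rho_4)$-stable at $(r(S),y)$, and that $\theta:=(K(S)^2\rho_2\rho_3)^{-1}=o(1)$. Then $ZSZ'$ is $(\rho_1,\rho_4)$-stable at $(x,y)$, and
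\[f_{ZSZ'}(x,y)=(1+O(\theta))\,K(S)^{-2}f_Z(x,l(S))\,f_{Z'}(r(S),y).\]
\end{mylem}

Stability will come from the randomness of the neighbouring words. In the next two lemmas, $x,y\in[0,1]$ are independent random variables satisfying
\begin{equation}\label{eq:diffuse}
\PP(|x-z|\le\rho)\le\beta\quad\text{and}\quad\PP(|y-z|\le\rho')\le\beta\qquad\text{for all }z\in\mathbb{C}.
\end{equation}

\begin{mylem}[Stability lemma]\label{lem:stable}
Let $Z\ne0$ be a combination of at most $d$ words, all with continuant at most $K$. With probability $1-O_d(\beta)$, the combination $Z$ is $(\rho,\rho')$-stable at $(x,y)$ and $|f_Z(x,y)|\gtrsim(\rho\rho'/K)^{2d}$. All constants depend only on $d$.
\end{mylem}

The next lemma is the one that lowers the frequency.

\begin{mylem}[Reduction lemma]\label{lem:reduce}
Fix $\gamma,\eta\in(0,1)$, $B'\ge1$ and $E\in\mathbb{N}$. Suppose that $1/K$ and $\beta$ are negligible and that $\rho,\rho'\ge K^{-B'}$. Let $G$ be a random word with a nonrandom number of digits. Suppose that $K\le K(G)<2K$, that no value of $G$ has probability above $K^{-\gamma}$, and that $M(G)$ lies in a fixed cube of side $K^{1-\eta}$. Then there are a bounded integer $R$ and a random combination $Z$, independent of $(x,y)$, with the following properties.
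\begin{enumerate}
\item[(a)] Let $\omega$ be a random variable independent of $G$ and $Z$. For any real function $\Phi(G,\omega)$, extended linearly in its first argument,
\[|\E\,e(\Phi(G,\omega))|^{2R}\le\E_Z|\E_\omega\,e(\Phi(Z,\omega))|.\]
\item[(b)] Outside an event of negligible probability, $Z$ is $(\rho,\rho')$-stable at $(x,y)$ and
\[K^{-C(E)}\le|f_Z(x,y)|\le K^{-\eta E},\]
where $C(E)$ depends only on $E,\gamma,B'$.
\item[(c)] If $G$ is a single digit, then $C(E)$ may be replaced by $C_1E$, where $C_1\ge1$ depends only on $\gamma,B'$.
\end{enumerate}
\end{mylem}

The last lemma finds a range of scales on which a random variable satisfies a ball condition.

\begin{mylem}[Window lemma]\label{lem:window}
Fix $a>0$ and $\kappa\in(0,1)$, and let $m_*$ be a positive integer with $2^{2\kappa m_*}\le\xi^a$. Let $v\in(0,1]$ be a random variable with $\PP(|v-v'|\le2^{-m_*})\le\xi^{-4a}$, where $v'$ is an independent copy. Let $X$ be a random variable with $|X|\le1$ and large mean. Then there are an integer $0\le m<m_*$ and an event $A$, determined by $v$, such that $\PP(A)\ge\xi^{-a-o(1)}$ and $\E(X\mid A)$ is large. On $A$ the variable $2^mv$ lies in an interval of length one, and
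\[\PP(2^mv\in L\mid A)\le\xi^{o(1)}|L|^\kappa\quad\text{for all intervals $L$ with }|L|\ge2^{-m_*}.\]
\end{mylem}

\section{The geometric argument}\label{sec:geom}
We now decide which pieces will remain random. We first fix the constants, all of which depend only on $\delta$. Put
\[\Lambda:=\frac{10}{\delta^2},\quad B:=\frac{3\Lambda}{\delta},\quad u_j:=c\Lambda^{-j},\quad\gamma:=\frac1{6B},\quad\eta:=\frac1{20B},\quad B':=201B\Lambda,\quad\kappa:=\frac1{400B\Lambda^2}.\]
These determine $C(E)$ and $C_1$ in Lemma \ref{lem:reduce}. Let $k$ be the integer given by Theorem \ref{thm:bourgain} for the exponent $\kappa/2$, and set $w:=u_{4k+1}/2$. Choose integers $j_0\ge4k+2$ and $k_1$ with
\begin{equation}\label{eq:const1}
Bu_{j_0}\le\frac{w}{100C_1},\qquad\Bigl(1-\frac{\eta}{2C_1}\Bigr)^{k_1}\le\frac w{10}.
\end{equation}
Put $j_1:=j_0+4k_1$ and $E_0:=\lceil64/(\eta u_{j_1})\rceil$. Only now do we choose $h$, subject to
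\begin{equation}\label{eq:const2}
h\le u_{j_1+1},\qquad2hC(E_0)\le w/20.
\end{equation}

\paragraph*{Segments.}
For $h\le u\le c$, cut after the first piece at which the accumulated size reaches $u$. By Lemma \ref{lem:pieces}(i), the accumulated size at this cut is at most $3u/\delta$. For $1\le j\le j_1+1$, let $I_j$ be the stretch between the cuts for $u_j$ and $u_{j-1}$. Larger values of $j$ thus correspond to earlier digits. Lemma \ref{lem:pieces}(iii) gives $H(I_j)\ge2\delta\Lambda u_j-6u_j/\delta$, and hence
\begin{equation}\label{eq:segments}
H(I_j)\ge u_j,\qquad u_j/2\le s(I_j)\le Bu_j.
\end{equation}
Moreover, the total size up to the end of $I_j$ is at most $Bu_j$.

\paragraph*{Sum-product blocks.}
The $k$ stretches $I_3,I_7,\ldots,I_{4k-1}$ are the \textbf{sum-product blocks}. The left and right \textbf{guards} of such a block $I_j$ are its neighbours $I_{j+1}$ and $I_{j-1}$. The unused stretches $I_1,I_5,\ldots,I_{4k+1}$ each have size at least $w$.

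\paragraph*{Reducing blocks.}
Call a piece $G$ \textbf{rich} if $s(G)>0$ and $H(G)\ge s(G)/(2B)$. By \eqref{eq:segments}, the rich pieces of $I_j$ have total entropy at least $u_j/2$, and so total size at least $u_j/4$.

Let $2\le j\le j_1$, and let $G$ be a rich piece of $I_j$. Its left guard is the stretch that begins with the preceding rich piece and ends just before $G$. Its right guard begins just after $G$ and ends with the next rich piece. The \textbf{span} of $G$ consists of $G$ and its two guards. These spans lie in $I_{j+1}I_jI_{j-1}$ and cover each piece at most three times, so their sizes sum to at most $9B\Lambda u_j$. Call $G$ \textbf{usable} if its span has size at most $100B\Lambda s(G)$. The usable pieces of $I_j$ then have total size at least $u_j/4-9u_j/100\ge u_j/8$.

We choose the \textbf{reducing blocks} according to two cases.
\begin{itemize}
\item \emph{Case 1: each $I_{j_0+4i}$, $1\le i\le k_1$, contains a usable piece that is a single digit.} Choose one such piece from each of these $k_1$ segments.
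\item \emph{Case 2: one of these segments contains no such piece.} Its usable pieces all have size at most $2h$. Number its rich pieces in order, and choose the usable pieces in one residue class modulo $4$, so that their total size is at least $u_{j_1}/32$.
\end{itemize}
In either case there are at least three rich pieces between any two reducing blocks.

\paragraph*{Separators.}
Let $n$ be the number of reducing blocks. We have obtained a factorization
\[G_1\cdots G_m=S_0X_1S_1X_2\cdots X_{n+k}S_{n+k}\]
into independent random words, where $X_1,\ldots,X_n$ are the reducing blocks and $X_{n+1},\ldots,X_{n+k}$ are the sum-product blocks. We call the $S_i$ \textbf{separators}. Put $x_i:=r(S_{i-1})$ and $y_i:=l(S_i)$. If the left and right guards of $X_i$ have sizes $g_i$ and $g_i'$, put
\[\rho_i:=\xi^{-2g_i},\qquad\rho_i':=\xi^{-2g_i'}.\]

The point $y_i$ lies in the closed cylinder of the right guard. The possible cylinders have disjoint interiors and lengths $\xi^{o(1)}\rho_i'$, so a disc of radius $\rho_i'$ meets $\xi^{o(1)}$ of them. The same applies to $x_i$ and the reversed left guard. Therefore $(x_i,y_i)$ satisfies \eqref{eq:diffuse} with
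\begin{equation}\label{eq:beta}
\beta=\xi^{-H_i+o(1)},
\end{equation}
where $H_i>0$ is the smaller of the entropies of the two guards.

Set $\rho_0'=\rho_{n+k+1}:=1/10$. The guards inside any one separator are disjoint, and leave over pieces of positive total size. For $S_n,\ldots,S_{n+k}$, the size left over is at least $w$. Hence the numbers $\theta_i:=(K(S_i)^2\rho_i'\rho_{i+1})^{-1}$ satisfy
\begin{equation}\label{eq:theta}
\theta_i=o(1)\quad\text{for all }i,\qquad\theta_i\le\xi^{-2w+o(1)}\quad\text{for }i\ge n.
\end{equation}

\section{Completing the argument}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{mainthm}]
For combinations $Z_1,\ldots,Z_{n+k}$, define the multilinear phase
\[\Phi(Z_1,\ldots,Z_{n+k}):=\xi\int_Jf_{S_0Z_1S_1\cdots Z_{n+k}S_{n+k}}(0,t)\,dt.\]
By Lemma \ref{lem:pieces}(iv), the mean of $e(\Phi(X_1,\ldots,X_{n+k}))$ is large. We modify this mean in four steps, each of which keeps it large, and then show that it is negligible. In the $i$th position, ``stable'' will mean $(\rho_i,\rho_i')$-stable at $(x_i,y_i)$.

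\paragraph*{Step 1: localizing the reducing blocks.}
Let $X_i$ be a reducing block, with continuant in $[K,2K)$. The values of $M(X_i)$ are covered by $O(K^{4\eta})$ disjoint cubes of side $K^{1-\eta}$. The cubes of probability below $K^{-5\eta}$ have negligible total probability. Condition on one of the other cubes, keeping the mean large. Since $X_i$ is rich, each of its values now has probability at most $K^{-1/(2B)+5\eta+o(1)}\le K^{-\gamma}$. Since it is usable, $\rho_i,\rho_i'\ge K^{-B'}$. Thus Lemma \ref{lem:reduce} applies, and gives a random combination $Z_{i,E}$ for each $E$.

Do this for each reducing block; the laws of the separators are unaffected. We will only use those $E$ with $E=E_0$ or $E\le2/s(X_i)$, and there are boundedly many of these.

\paragraph*{Step 2: freezing the separators.}
Let $X_i=I_j$ be a sum-product block, and let $X_i'$ be an independent copy. Call the pair $(X_i,X_i')$ \emph{good} if $X_i-X_i'$ is stable and
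\[|f_{X_i-X_i'}(x_i,y_i)|>\xi^{-21B\Lambda u_j}.\]
By \eqref{eq:segments}, we have $\PP(X_i=X_i')\le\xi^{-u_j+o(1)}$ and $4(2g_i+2g_i'+s(I_j))\le20B\Lambda u_j$. Lemma \ref{lem:stable} with $d=2$, together with \eqref{eq:beta}, shows that the pair fails to be good with probability at most $\xi^{-u_{j+1}+o(1)}$.

By Markov's inequality, the separators have the following two properties outside an event of negligible probability.
\begin{itemize}
\item For each sum-product block $X_i=I_j$, the conditional probability that the pair is not good is at most $\xi^{-u_{j+1}/2}$.
\item For each $Z_{i,E}$, the conclusions of Lemma \ref{lem:reduce}(b) and (c) fail with negligible conditional probability.
\end{itemize}
Fix separators with these properties for which the mean remains large.

\paragraph*{Step 3: choosing windows.}
For each sum-product block $X_i=I_j$ in turn, apply Lemma \ref{lem:window} with $v=f_{X_i}(x_i,y_i)$, $X=e(\Phi)$ and $a=u_{j+1}/8$. Take for $m_*$ the least integer with $2^{-m_*}\le\xi^{-21B\Lambda u_j}$. The hypotheses hold by Step 2, and because $42B\Lambda^2\kappa<1/8$. Condition on the resulting event, write $m_i$ for the resulting integer, and put $V_i:=2^{m_i}f_{X_i}(x_i,y_i)$. Then $V_i$ lies in an interval of length one, and
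\begin{equation}\label{eq:Vball}
\PP(V_i\in L)\le\xi^{o(1)}|L|^\kappa\qquad\text{whenever }|L|\ge\xi^{-w}.
\end{equation}
For two independent copies of the conditioned block, the pair fails to be good with probability at most $\xi^{-4a+2a+o(1)}$. This is still negligible.

Define
\[\lambda_0:=\xi\prod_{i=n}^{n+k}K(S_i)^{-2}\prod_{i=n+1}^{n+k}2^{-m_i}\int_J\frac{dt}{(1+r(S_{n+k})t)^2}.\]
The first product is at least $\xi^{-0.12-o(1)}$, by Lemma \ref{lem:pieces}(ii). The second is at least $\xi^{-42B\Lambda u_3}\ge\xi^{-0.13}$. Since $|J|\ge\xi^{-1/2}$, we get $\xi^{1/5}\le\lambda_0\le\xi$.

\paragraph*{Step 4: lowering the frequency.}
We replace the reducing blocks, one at a time, by fixed stable combinations $Z_i$. We keep track of an excess $\tau\in[0,1]$, whose initial value is $\log_\xi\lambda_0-w/2$.

If $\tau\le w/10$, we condition on a value $Z_i$ of $X_i$ that keeps the mean large, and leave $\tau$ unchanged. If $\tau>w/10$, we choose $E$ as described below, and apply Lemma \ref{lem:reduce}(a) with $\omega$ the tuple of the other blocks that are still random. By Step 2, some value $Z_i$ of $Z_{i,E}$ keeps the mean large and satisfies the conclusions of parts (b) and (c). We then subtract $-\log_\xi|f_{Z_i}(x_i,y_i)|$ from $\tau$.

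In Case 1, let the digit $X_i$ lie in $[K,2K)$, and take $E=\lfloor\tau/(C_1\log_\xi K)\rfloor$. By \eqref{eq:const1}, the number inside the floor exceeds $2$. So the amount subtracted is between $\eta\tau/(2C_1)$ and $\tau$. Again by \eqref{eq:const1}, our $k_1$ blocks suffice to bring $\tau$ into $[0,w/10]$.

In Case 2, take $E=E_0$. By \eqref{eq:const2}, each step subtracts at most $w/20+o(1)$, so $\tau$ stays nonnegative. Using all the blocks would subtract at least $\eta E_0u_{j_1}/32-o(1)>1$. So here too $\tau$ ends in $[0,w/10]$.

Let $Z_*:=S_0Z_1S_1\cdots S_{n-1}Z_n$. Apply Lemma \ref{lem:glue} repeatedly, starting from the empty word at $(0,l(S_0))$ and using \eqref{eq:theta}. We find that $Z_*$ is $(1/10,\rho_n')$-stable at $(0,y_n)$, and that
\[|f_{Z_*}(0,y_n)|\asymp\prod_{i=0}^{n-1}K(S_i)^{-2}\prod_{i=1}^n|f_{Z_i}(x_i,y_i)|.\]
By \eqref{eq:const1}, these separators and the blocks that were simply conditioned have total size at most $w/100$. The other factors were accounted for in $\tau$. Hence the real number $\lambda:=\lambda_0f_{Z_*}(0,y_n)$ satisfies
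\begin{equation}\label{eq:lambda}
\xi^{0.48w-o(1)}\le|\lambda|\le\xi^{0.6w+o(1)}.
\end{equation}

\paragraph*{Step 5: the sum-product estimate.}
Only the sum-product blocks remain random. Applying the Cauchy--Schwarz inequality once for each of them shows that
\[\E\,e\bigl(\Phi(Z_1,\ldots,Z_n,X_{n+1}-X_{n+1}',\ldots,X_{n+k}-X_{n+k}')\bigr)\]
is large, where the primes denote independent copies. Outside an event of negligible probability, all $k$ pairs are good. In that case we apply Lemma \ref{lem:glue} along the remaining separators, ending with the empty word at $(r(S_{n+k}),t)$, and integrate over $t\in J$. By \eqref{eq:theta}, the phase equals
\[\bigl(1+O(\xi^{-2w+o(1)})\bigr)\,\lambda\,\Delta_1\cdots\Delta_k,\qquad\text{where }\Delta_i:=V_{n+i}-V_{n+i}'\in[-1,1].\]
The error is negligible by \eqref{eq:lambda}. Therefore $\E\,e(\lambda\Delta_1\cdots\Delta_k)$ is large.

The $\Delta_i$ are independent, and they inherit the bound \eqref{eq:Vball}. In particular, the event that some $|\Delta_i|\le\xi^{-w/(10k)}$ has negligible probability. Split the remaining range of each $\Delta_i$ by sign and into dyadic intervals, and rescale each part to $[1/2,1]$. We obtain $O((\log\xi)^k)$ integrals
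\[\int e(\lambda't_1\cdots t_k)\,d\nu_1(t_1)\cdots d\nu_k(t_k),\qquad\xi^{w/3}\le|\lambda'|\le\xi^{2w/3},\]
where each $\nu_i$ has mass at most one. The rescaling only expands intervals, so $\nu_i([t-b,t+b])\le\xi^{o(1)}b^\kappa$ for all $b\ge|\lambda'|^{-1}$. For any fixed $\epsilon>0$ and $b\le|\lambda'|^{-\epsilon}$, this is eventually at most $b^{\kappa/2}$. By Theorem \ref{thm:bourgain} each integral is negligible, and so is their sum. This contradiction proves the theorem.
\end{proof}

\section{Continued fraction lemmas}\label{sec:CF}
\begin{proof}[Proof of Lemma \ref{lem:glue}]
Write $l=l(S)$ and $r=r(S)$. Since $\det M(S)=\pm1$, we have
\[M(S)=K(S)\begin{pmatrix}1&r\\ l&lr+\epsilon\end{pmatrix},\qquad\epsilon=\pm K(S)^{-2}.\]
Also $\ell_G(x,y)=(1,x)M(G)(1,y)^T$. So for any words $G,G'$,
\[\ell_{GSG'}(x',y')=K(S)\bigl(\ell_G(x',l)\,\ell_{G'}(r,y')+\epsilon\,\partial_2\ell_G(x',l)\,\partial_1\ell_{G'}(r,y')\bigr).\]
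Let $x',y'$ be within $1/10$ of $[0,1]$. By \eqref{eq:ellsize}, the second term is $O(|\epsilon|)=o(1)$ times the first. We may therefore expand the power $-2$ by the binomial series. An affine function $\ell$ of one variable satisfies $(\ell^{-2})^{(j)}=(-1)^j(j+1)!\,(\ell')^j\ell^{-j-2}$, and we obtain the exact identity
\[f_{GSG'}(x',y')=K(S)^{-2}\sum_{j\ge0}\frac{(-\epsilon)^j}{j!\,(j+1)!}\,\partial_2^jf_G(x',l)\,\partial_1^jf_{G'}(r,y').\]
Both sides are bilinear, so the identity also holds with $Z,Z'$ in place of $G,G'$.

Suppose that $|x'-x|\le\rho_1$ and $|y'-y|\le\rho_4$. By stability and Cauchy's estimates, the $j$th term of the sum is $O(\theta^j|f_Z(x,l)f_{Z'}(r,y)|)$, uniformly in $j$. Taking $(x',y')=(x,y)$ and separating the term $j=0$ gives the stated formula. Summing over all $j$ for general $(x',y')$ then gives stability.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
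Write $f_Z=P/\prod_G\ell_G^2$, where the product is over the distinct words occurring in $Z$. Then $P$ has integer coefficients, and degree at most $2d$ in each variable. Each $\ell_G$ is irreducible, because $\det M(G)\ne0$. No two are proportional, because $l(G)$ determines $G$ among words with a given number of digits. The poles of $f_Z$ therefore cannot cancel, and $P\ne0$.

Expand $P(x',y+t)=\sum_jP_j(x')t^j$, where the polynomials $P_j$ depend on $y$. Condition on $y$. With probability $1-O_d(\beta)$, the point $x$ is at distance more than $\rho$ from all roots of the nonzero $P_j$. In that case $P(x,\cdot)\ne0$, and factorizing gives $|P_j(x')|\le4^d|P_j(x)|$ whenever $|x'-x|\le\rho$.

Now condition instead on a value of $x$ with $P(x,\cdot)\ne0$. With probability $1-O_d(\beta)$, the point $y$ is at distance more than $\rho'$ from all roots of $P(x,\cdot)$. Then $P(x,y)\ne0$, and factorizing gives $\sum_j|P_j(x)|(\rho')^j\le4^d|P(x,y)|$.

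When both events occur, $|P|\le16^d|P(x,y)|$ on the whole bidisc. With \eqref{eq:ellsize}, this proves stability. Finally, take a monomial of $P$ of maximal total degree. Its coefficient is a nonzero integer, and is also a Taylor coefficient of $P$ at $(x,y)$. By Cauchy's estimates, the maximum of $|P|$ on the bidisc is at least $(\rho\rho')^{2d}$. This gives the lower bound.
\end{proof}

\section{Proof of the reduction lemma}\label{sec:reduce}
\begin{proof}[Proof of Lemma \ref{lem:reduce}]
Let $G_1,\ldots,G_R$ now denote independent copies of $G$, where $R$ is chosen below. Let $T$ be the list of the sums $\sum_jQ(M(G_j))$, as $Q$ runs over the monomials of degree less than $E$ in the four matrix entries. Then $T$ takes $O(K^{E^5})$ values. If $G$ is a single digit, only one entry varies, and $T$ takes $O(K^{E^2})$ values. Write $N_T$ for the number of values. Given $T$, let $(G_1',\ldots,G_R')$ be a conditionally independent copy of $(G_1,\ldots,G_R)$, and put
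\[Z:=G_1+\cdots+G_R-G_1'-\cdots-G_R'.\]

By H\"older's inequality, followed by the Cauchy--Schwarz inequality in $T$,
\[|\E\,e(\Phi(G,\omega))|^{2R}\le\E_\omega\Bigl|\E_{G_1,\ldots,G_R}\,e\Bigl(\sum_j\Phi(G_j,\omega)\Bigr)\Bigr|^2\le\E_\omega\E_Z\,e(\Phi(Z,\omega)).\]
This proves (a).

For the upper bound in (b), let $\ell_0$ be one possible value of $\ell_G(x,y)$. Every other value is $\ell_0(1+O(K^{-\eta}))$. By Taylor's theorem, $f_G(x,y)$ is a polynomial of degree less than $E$ in the entries of $M(G)$, up to an error $O(K^{-2-\eta E})$. The polynomial part cancels in $f_Z$, since the two tuples have the same $T$. Hence $|f_Z(x,y)|\le K^{-\eta E}$ for large $K$.

For the lower bounds, let $\PP_0$ denote the law under which the two tuples are fully independent. For any event $\mathcal{E}$ concerning the two tuples,
\begin{equation}\label{eq:coupling}
\PP(\mathcal{E})\le2\bigl(N_T\,\PP_0(\mathcal{E})\bigr)^{1/2}.
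\end{equation}
Indeed, the values of $T$ with probability below $b$ contribute at most $N_Tb$. The other values contribute at most $\PP_0(\mathcal{E})/b$, and we optimize over $b$.

\paragraph*{General words.}
Take $R=\lceil2E^5/\gamma\rceil$. Then $\PP_0(Z=0)\le R!\,K^{-\gamma R}$, so $\PP(Z=0)$ is negligible by \eqref{eq:coupling}. Lemma \ref{lem:stable} with $d=2R$ now proves (b), with $C(E)=4R(2B'+1)+1$.

\paragraph*{Single digits.}
If $G=(a)$, then $f_G(x,y)=(a+x+y)^{-2}$. Take $D=\lceil4E/\gamma\rceil$ and $R=D(D+1)/2$. Fix $x,y$ for the moment, and put $t_a:=K/(a+x+y)$. These points lie in $(0,1]$ and are $1/(16K)$-separated. Writing $a_j,a_j'$ for the digits in the two tuples, set
\[\Sigma_i:=\sum_{j=1}^R\bigl(t_{a_j}^i-t_{a_j'}^i\bigr),\qquad1\le i\le D.\]
Under $\PP_0$, the characteristic function of $(\Sigma_1,\ldots,\Sigma_D)$ at $\zeta\in\mathbb{R}^D$ is
\[\Bigl|\sum_a\PP(G=(a))\,e(\zeta_1t_a+\cdots+\zeta_Dt_a^D)\Bigr|^{2R}.\]
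The indicator of a cube of side $K^{-D}$ has a majorant whose Fourier transform is $O(K^{-D^2})$ and is supported in a ball of radius $O(K^D)$. Also $\sum_a\PP(G=(a))^2\le K^{-\gamma}$. So Theorem \ref{thm:BDG} shows that $(\Sigma_1,\ldots,\Sigma_D)$ lies in any given such cube with $\PP_0$-probability at most $K^{-\gamma R+o(1)}$.

Let $\mathcal{E}$ be the event that $|\Sigma_i|\le K^{-D}$ for all $2\le i\le D$. Since $|\Sigma_1|\le R$, this event is covered by $O(K^D)$ cubes. We have $\gamma R\ge2DE\ge D+4E^2$, so \eqref{eq:coupling} shows that $\PP(\mathcal{E})$ is negligible, uniformly in $x,y$. Outside $\mathcal{E}$, some $2\le i\le D$ satisfies
\[|\partial_1^{\,i-2}f_Z(x,y)|=(i-1)!\,K^{-i}|\Sigma_i|\ge K^{-2D}.\]
In particular $Z\ne0$. Letting $x,y$ be random again, Lemma \ref{lem:stable} shows that $Z$ is stable outside a further event of negligible probability. Cauchy's estimates then give
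\[|f_Z(x,y)|\gtrsim\rho^DK^{-2D}\ge K^{-(B'+2)D}.\]
Since $D\le5E/\gamma$, this proves (c).
\end{proof}

\section{Geometry of the conditional measures}\label{sec:window}
\begin{proof}[Proof of Lemma \ref{lem:window}]
Let $\pi_j(v)$ be the probability of the dyadic interval $(i2^{-j},(i+1)2^{-j}]$ containing $v$. Let $m(v)$ be the least $j\in[0,2m_*]$ maximizing $2^{\kappa j}\pi_j(v)$. Since $\pi_0=1$, we have $\pi_{m(v)}(v)\ge2^{-2\kappa m_*}\ge\xi^{-a}$. If $m(v)\ge m_*$, it follows that $\pi_{m_*}(v)\ge\xi^{-a}$. This has probability at most $\xi^{-3a}$, because $\E\,\pi_{m_*}(v)\le\xi^{-4a}$.

Partition the remaining event into the events $A=\{m(v)=m,\ v\in Q\}$, where $m<m_*$ and $Q$ is a dyadic interval of length $2^{-m}$. Put $b:=|\E X|$. The events with $\PP(A)<b\,\PP(v\in Q)/(4m_*)$ have total probability at most $b/4$. So some other event $A$ has $|\E(X\mid A)|\ge b/2$. As $m_*=O(\log\xi)$, it satisfies
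\[\PP(A)\ge\xi^{-o(1)}\PP(v\in Q)\ge\xi^{-a-o(1)}.\]
On $A$, maximality gives $\pi_{m+j}(v)\le2^{-\kappa j}\PP(v\in Q)$ for $0\le j\le m_*$. Dividing by $\PP(A)$ proves the ball condition.
\end{proof}

\section{Construction of the measures}\label{sec:measures}
To deduce the remaining theorems, we construct measures with small memory and verify the ball condition by the following criterion.

\begin{mylem}\label{lem:ball}
Suppose there are $\epsilon,A>0$ such that every nonempty word $G$ with $\mu(\cyl(G))>0$ satisfies $\mu(\cyl(G))\lesssim K(G)^{-\epsilon}$ and $K(G)\lesssim K'(G)^A$. Then $\mu$ satisfies a ball condition with exponent $\epsilon/(2A)$.
\end{mylem}
\begin{proof}
Let $L$ be a short interval. For almost every $x\in L$, consider the last cylinder of $x$ with length at least $|L|$. The next cylinder has continuant $\gtrsim|L|^{-1/2}$. So this one has continuant $\gtrsim|L|^{-1/(2A)}$, and measure $\lesssim|L|^{\epsilon/(2A)}$. The maximal cylinders obtained in this way have disjoint interiors, meet $L$, and have length at least $|L|$. There are therefore at most three of them.
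\end{proof}

We also use the Jarn\'ik--Besicovitch bound: the numbers with $q_{n+1}>q_n^A$ infinitely often form a set of Hausdorff dimension at most $2/(A+1)$. In particular, the Liouville numbers have dimension zero. This proves the ``only if'' parts of Theorems \ref{typethm} and \ref{exactthm}, since in the excluded cases every irrational in the set is Liouville.

\begin{proof}[Proof of Theorem \ref{digitthm}]
Suppose that $\dim_HE(\mathcal{A})>2\epsilon>0$. Choose an integer $b\ge2$ such that $\vartheta:=2^{-\epsilon}+\sum_{j\ge b}2^{-\epsilon j}<1$. Give the digit $a$ the label $1$ if $a<2^b$, and the label $\lfloor\log_2a\rfloor$ otherwise. For $x\in E(\mathcal{A})$, let $W_n(x)$ be the sum of its first $n$ labels. Let $N_n(x)$ be the number of words in $\mathcal{A}_1\times\cdots\times\mathcal{A}_n$ with the same sequence of labels. By \eqref{eq:continuants}, we have $W_n\asymp1+\log q_n$, and the $n$th cylinder of $x$ has length at most $2^{1-W_n}$.

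Cover the points with $N_n\le2^{\epsilon W_n}$ by their $n$th cylinders. Summing over label sequences shows that the $2\epsilon$-th powers of the lengths total $O(\vartheta^n)$. So the points with $N_n\le2^{\epsilon W_n}$ for infinitely many $n$ form a set of dimension at most $2\epsilon$. We can therefore choose a non-Liouville $x\in E(\mathcal{A})$ with $N_n(x)\gtrsim2^{\epsilon W_n(x)}$. Being non-Liouville, it satisfies $W_{n+1}(x)\lesssim W_n(x)$.

Choose the digits independently, with $a_n$ uniform among the elements of $\mathcal{A}_n$ that have the same label as the $n$th digit of $x$. The resulting measure has compact support in $E(\mathcal{A})$, and gives its $n$th cylinders mass $1/N_n(x)$. Lemma \ref{lem:ball} and Theorem \ref{mainthm} apply. The converse implication holds for all Borel sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typethm}]
Suppose that $\alpha$ is not Liouville. Put $Q_0=1$, and let $Q_j$ be the first convergent denominator of $\alpha$ that is at least $100Q_{j-1}$. Every convergent denominator of $\alpha$ is within a factor $100$ of some $Q_j$, and $Q_j\lesssim Q_{j-1}^A$ for some $A$.

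Put $t_{-1}=0$ and $t_0=1$. Choose $a_j$ uniformly among the integers in $[Q_j/t_{j-1},2Q_j/t_{j-1}]$. Let $t_j$ be $a_jt_{j-1}+t_{j-2}$, rounded up to a multiple of $Q_j/j^2$. By induction,
\[Q_j\le t_j\le4Q_j,\qquad q_j\le t_j\le q_j\prod_{i\le j}(1+i^{-2})\le4q_j.\]
So $q_j\asymp Q_j$, and every point in the compact support of this measure has the type of $\alpha$. The state $(t_j,t_{j-1})$ takes $O(j^4)$ values, so the measure has small memory. There are at least $(Q_j/Q_{j-1})^{1/2}$ choices for $a_j$, so the $j$th cylinders have mass at most $Q_j^{-1/2}$. Lemma \ref{lem:ball} and Theorem \ref{mainthm} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exactthm}]
As in \cite{Bugeaud,FW2}, we insert sparse large digits into a sequence of bounded ones. Choose $A$ and a rapidly increasing sequence $Q_j$ with $\psi(Q_j)\ge Q_j^{-A}$. Put $n_j=\lfloor\frac12\log Q_j\rfloor$ and $m_j=\lfloor n_j^{1/4}\rfloor$. The digits are independent and uniform on $\{1,2\}$, except in the positions $n_j+1,\ldots,n_j+m_j+1$. To describe these, we drop the index $j$.

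Run the recursion $q_i=a_iq_{i-1}+q_{i-2}$ up to time $n$, rounding up to a power of $1+e^{-\sqrt n}$ at each step. This needs a register with $e^{O(\sqrt n)}$ possible values, and determines $q_n$ and $q_{n-1}$ with relative error $O(ne^{-\sqrt n})$. Appending a word $G\in\{1,2\}^m$ gives the denominator
\[q(G)=q_nK(G)+q_{n-1}p(G)\le Q^{2/3}.\]
The register confines $q(G)$ to an interval $L_G$ of relative length $O(ne^{-\sqrt n})$.

The first $n/2$ digits of $q_{n-1}/q_n$ are at most $2$. Hence $|u+vq_{n-1}/q_n|\gtrsim3^{-m}$ for all nonzero integer pairs $(u,v)$ with $|v|\le3^m$. The $2^m$ numbers $q(G)$ thus have relative separation $\gtrsim9^{-m}$, and the intervals $L_G$ are disjoint. The monotone function $\log\psi$ varies by $O(n)$ on $[1,Q]$, so it varies by $O(n2^{-m})=o(1)$ on some $L_G$. Append the first such $G$, followed by the digit
\[b=\Bigl\lceil\max_{q\in L_G\cap\mathbb{N}}\frac1{q^2\psi(q)}\Bigr\rceil.\]
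Both $G$ and $b$ are functions of the register.

The convergent $p/q$ just before $b$ satisfies $1/((b+2)q^2)\le|x-p/q|\le1/(bq^2)$. Its error therefore lies between $(1-o(1))\psi(q)$ and $\psi(q)$. All other reduced fractions satisfy $|x-p/q|\gtrsim q^{-2}$. Since $\psi$ is non-increasing, the lower bound $(1-o(1))\psi(q)$ extends to unreduced fractions. So the compact support of our measure lies in $\Exact(\psi)$.

To generate $N$ digits we need only the registers with $n_j\le N$, which together take $e^{O(\sqrt N)}$ values. Moreover, $\log q_N\asymp N$ for large $N$, and the $N$th cylinders have mass at most $2^{-N/2}$. Lemma \ref{lem:ball} and Theorem \ref{mainthm} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normalthm}]
Let $P_n$ be the law of $a_n$. Starting from $U_0=W_0=1$, let $U_n$ and $W_n$ be $U_{n-1}-\log P_n(a_n)$ and $W_{n-1}+\log(a_n+1)$ respectively, each rounded up to a power of $1+n^{-2}$. Then
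\[U_n\asymp1-\log\mu(\cyl(a_1,\ldots,a_n)),\qquad W_n\asymp1+\log q_n.\]
For $C\in\mathbb{N}$, let $E_C$ be the set on which $W_n/C\le U_n\le CW_n$ and $W_n\le CW_{n-1}$ for all $n$.

We claim that $\mu(E_C)\to1$. The points where $\mu$ has lower local dimension zero form a set of Hausdorff dimension zero, as do the Liouville numbers. So almost every point satisfies $U_n\gtrsim W_n$ and $W_n\lesssim W_{n-1}$, with constants depending on the point. The $n$th cylinders of mass below $\prod_i(a_i+1)^{-3}$ have total mass at most $4^{-n}$. By the Borel--Cantelli lemma, $U_n\lesssim W_n$ almost everywhere as well, and the claim follows.

On $E_C$ the state $(U_n,W_n)$ takes $O_C(n^6)$ values. Since $E_C$ is defined by conditions on consecutive states, conditioning on it preserves the Markov property in Definition \ref{def:memory}. For large $C$, the conditioned measure thus has small memory and satisfies the hypotheses of Lemma \ref{lem:ball}. It has polynomial Fourier decay by Theorem \ref{mainthm}, so almost every point of $E_C$ is normal. Letting $C\to\infty$ gives both assertions.
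\end{proof}

\appendix
\section{Appendix: Two quoted estimates}
The first estimate is Bourgain's theorem on multiplicative convolutions \cite{Bourgain}. The version for distinct measures stated here is a special case of \cite[Proposition 3.2]{BD}.

\begin{mythm}\label{thm:bourgain}
For every $\kappa>0$ there are $k\in\mathbb{N}$ and $\epsilon,C>0$ with the following property. Let $|\lambda|\ge1$, and let $\nu_1,\ldots,\nu_k$ be measures on $[1/2,1]$ of mass at most one. Suppose that $\nu_i([t-b,t+b])\le b^\kappa$ for all $i$, all $t$, and all $b\in[|\lambda|^{-1},|\lambda|^{-\epsilon}]$. Then
\[\Bigl|\int e(\lambda t_1\cdots t_k)\,d\nu_1(t_1)\cdots d\nu_k(t_k)\Bigr|\le C|\lambda|^{-\epsilon}.\]
\end{mythm}

The second is the weighted form of Vinogradov's mean value theorem for separated real points, due to Bourgain, Demeter and Guth \cite[Theorem 4.1]{BDG}.

\begin{mythm}\label{thm:BDG}
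Let $D\ge2$, $R=D(D+1)/2$, $N\ge1$ and $\epsilon>0$. Let $\mathcal{T}\subset(0,1]$ be a $1/N$-separated set, and let $\mathcal{B}\subset\mathbb{R}^D$ be a ball of radius at least $N^D$. For all complex coefficients $(c_t)_{t\in\mathcal{T}}$,
\[\frac1{|\mathcal{B}|}\int_{\mathcal{B}}\Bigl|\sum_{t\in\mathcal{T}}c_t\,e(\zeta_1t+\cdots+\zeta_Dt^D)\Bigr|^{2R}d\zeta\lesssim_{D,\epsilon}N^\epsilon\Bigl(\sum_{t\in\mathcal{T}}|c_t|^2\Bigr)^R.\]
\end{mythm}

\end{document}
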